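\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\bH}{\mathbf H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\jn}{\langle n\rangle}
\DeclareMathOperator{\Div}{div}

\title[Sharp Strichartz estimates in a physical vacuum]{Sharp Strichartz estimates for all smooth compressible Euler backgrounds in a physical vacuum, and existence of rough irrotational flows}
\author{Claude}
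\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the acoustic wave equation obtained by linearizing the irrotational compressible Euler equations with a physical vacuum boundary. Avadanei recently proved Strichartz estimates for it on the isotropic affine background, for wave-admissible exponents and strictly above the critical regularity. We prove them on every smooth background, and we find the exact range of Sobolev indices, endpoint included, for every pair of exponents in $[2,\infty]^2$. We also show that they fail on some backgrounds in the Ifrim--Tataru well-posedness class. Finally, we construct solutions of the nonlinear irrotational problem for data that are more than $3/4$ of a derivative above scaling when $d\ge3$, and more than $7/8$ when $d=2$. The previous existence theory requires more than one derivative.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
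\tableofcontents

\section{Introduction}

This paper is about dispersion in an isentropic gas that occupies a moving domain $\Omega_t\subset\R^d$, $d\ge2$, and is surrounded by vacuum. Its density and velocity satisfy
\[
\rho_t+\Div(\rho v)=0,\qquad \rho(v_t+v\cdot\nabla v)+\nabla\rho^{\kappa+1}=0,\qquad\kappa>0.
\]
In the physical vacuum regime, the square of the sound speed is comparable to the distance to $\Gamma_t=\p\Omega_t$. Sound rays near $\Gamma_t$ then return to it arbitrarily often, and the usual parametrices do not apply.

\subsection{Notations and the good variables}
With $r=\frac{\kappa+1}{\kappa}\rho^\kappa$ and $D_t=\p_t+v\cdot\nabla$, the system becomes
\begin{equation}\label{euler}
D_tr+\kappa r\Div v=0,\qquad D_tv+\nabla r=0.
\end{equation}
For irrotational flows, the linearized velocity potential solves
\begin{equation}\label{wave}
\big(D_t^2-\kappa r\Delta-\nabla r\cdot\nabla+\kappa(\Div v)D_t\big)u=0,\qquad (u,D_tu)(0)=(u_0,u_1);
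\end{equation}
see \cite{A1}. All our domains are bounded and connected. A \emph{smooth background} is a solution of \eqref{euler} on $[0,T]$, in smooth domains $\Omega_t$, which is smooth up to the boundary and has $r>0$ in $\Omega_t$ and $r=0$, $\nabla r\ne0$ on $\Gamma_t$. Throughout, $\sigma=1/\kappa$.

\subsection{Function spaces}
Let $H^{j,a}$ be the space with norm $\sum_{|\alpha|\le j}\|r^a\p^\alpha f\|_{L^2}$. Following Ifrim and Tataru \cite{IT}, we put
\[
\cH^{2k}=H^{2k,k+\frac{\sigma-1}2}\times H^{2k,k+\frac\sigma2},\qquad\cH=\cH^0,
\]
with fractional indices defined by interpolation. The phase space $\bH^{2k}$ consists of the states $(r,v)\in\cH^{2k}$ for which $r$ vanishes simply on the boundary. The scale invariant index is $2k_0=d+1+\sigma$. By \cite[Theorem 2]{IT}, the system \eqref{euler} is locally well-posed in $\bH^{2k}$ for $2k>2k_0+1$. The growth of these norms is governed by the time integral of a control parameter $B\lesssim\|\nabla v\|_{L^\infty}+\|\nabla r\|_{C^{1/2}}$. This is the reason for asking when
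\begin{equation}\label{str}
\|\nabla^2u\|_{L^q([0,T];L^p(\Omega_t))}\lesssim\|(u_1,\nabla u_0)\|_{\cH^{2s}}.
\end{equation}

\subsection{Main results}
\begin{definition}
For $2\le q,p\le\infty$ let $\beta=(d-1)(\frac12-\frac1p)$ and
\[
2s_{q,p}=d+2+\sigma-\frac{2d}p-\min\Big\{\frac1q,\frac\beta2\Big\}.
\]
The pair $(q,p)$ is \emph{admissible} if $2/q\le\beta$. It is \emph{exceptional} if $(q,p)=(\infty,\infty)$, or if $(q,p)=(2,\infty)$ and $d\ge3$.
\end{definition}

Avadanei proved \eqref{str} for $s>s_{q,p}$ and admissible pairs with $(d,q,p)\ne(3,2,\infty)$ in two cases where the variables separate: the half-space model $r=x_d$, $v=0$ in \cite{A1}, and the isotropic affine ball in \cite{A2}. For admissible pairs and $k_0<s<s_{q,p}$, he gave counterexamples on general backgrounds \cite{A2}. Our main theorem answers the question for all smooth backgrounds and all exponents.

\begin{theorem}\label{main}
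Let $d\ge2$ and $\kappa>0$, and let $(r,v)$ be any smooth background on $[0,T]$. Let $2\le q,p\le\infty$ and $s\ge0$.
\begin{enumerate}
\item[a)] If $(q,p)$ is not exceptional, then \eqref{str} holds for all solutions of \eqref{wave} if and only if $s\ge s_{q,p}$.
\item[b)] If $(q,p)$ is exceptional, then it holds if and only if $s>s_{q,p}$.
\end{enumerate}
\end{theorem}

The counterexamples of \cite{A2} allow any background in $C([0,T];\bH^{2k})$ with $k>k_0$ and $B\in L^1$. The positive result does not extend to that class, however smooth the data are.

\begin{theorem}\label{rough}
Let $2\le q,p\le\infty$ and $2k_0+1<2k<2k_0+3-\frac1q-\frac{2d}p$. There is an irrotational solution $(r,v)\in C([0,T];\bH^{2k})$ of \eqref{euler} on which \eqref{str} fails for every $s$.
\end{theorem}

Nevertheless, dispersion does improve the nonlinear theory at low regularity.

\begin{theorem}\label{nonlinear}
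Assume that
\[
2k>2k_0+\tfrac34\quad\text{if }d\ge3,\qquad 2k>2k_0+\tfrac78\quad\text{if }d=2.
\]
Let $(r_0,\nabla\phi_0)\in\bH^{2k}$ with $\phi_0\in H^{2k+1,k+\sigma/2}$. Then \eqref{euler} has a solution $(r,v)$ with these data on some interval $[0,T]$, and
\[
\|\nabla v\|_{L^2([0,T];L^\infty)}+\|\nabla r\|_{L^2([0,T];C^{1/2})}<\infty.
\]
It is the limit in $L^\infty_t(C^1\times C^{1/2})$ of regular solutions that are uniformly bounded in $\bH^{2k}$.
\end{theorem}

\begin{remark}
Two thresholds remain open. We do not determine the least regularity of the background for which Theorem \ref{main} holds. Also, Theorem \ref{nonlinear} gains half of what Theorem \ref{main} suggests, since $2s_{2,\infty}$ equals $2k_0+\frac12$ for $d\ge3$ and $2k_0+\frac34$ for $d=2$. We do not discuss continuity of the data-to-solution map.
\end{remark}

\subsection{Further historical comments}
Regular multidimensional solutions with a physical vacuum were constructed by Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}. To our knowledge, the threshold $2k_0+1$ of \cite{IT} has not been lowered before. The lowest gallery mode of \eqref{wave} has the dispersion relation of gravity water waves. For those, Strichartz estimates were used to lower the well-posedness threshold by Alazard--Burq--Zuily \cite{ABZ} and Ai \cite{Ai}.

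Several ingredients of our proofs come from earlier work. The Laguerre modes of the half-space, the decomposition in normal and tangential frequencies, and the use of the lowest mode as a counterexample are in \cite{A1,A2}. Mode-by-mode dispersive estimates were used on the Heisenberg group by Bahouri--G\'erard--Xu \cite{BGX}, and for Baouendi--Grushin operators by Burq--Latocca \cite{BL}, who also let the time interval depend on the mode. Frequency dependent time intervals go back to Bahouri--Chemin \cite{BC} and Tataru \cite{T}, and Theorem \ref{nonlinear} is the analogue of their gain for quasilinear wave equations. For $p=\infty$ we follow Guo--Li--Nakanishi--Yan \cite{GLNY}, both in summing the kernels and in using a random path, an idea that originates with Montgomery-Smith \cite{MS}. The construction of rough solutions from regularized data is that of \cite{IT}.

\subsection{An outline of the paper}
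The following observation replaces separation of variables. A wave with time frequency $\La$ and tangential frequency $L\ge\La$ has mode number about $N=\La^2/L$. It stays within distance $N^2/\La^2$ of the boundary and moves along it with speed $N/\La$. On time intervals of length $1/N$ we can therefore freeze the coefficients in space, on tangential cubes of side $1/\La$, and the coupling between modes is perturbative. Adding up the intervals costs $N^{1/q}$. The tangential estimate gains $N^{-\beta}$ over the worst case $N=1$, and $\beta\ge2/q$, so there is no net loss.

Section \ref{s:prelim} contains preliminaries and Section \ref{s:spec} the spectral analysis. Section \ref{s:counter} proves the necessity in Theorem \ref{main}, as well as Theorem \ref{rough}. Section \ref{s:proof} proves the Strichartz estimates, and Section \ref{s:nl} proves Theorem \ref{nonlinear}.

\section{Preliminaries}\label{s:prelim}

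\subsection{Lagrangian coordinates}
Let $X_t$ be the flow of a smooth background. Put $r_0=r(0)$, $m=(\det DX_t)^\kappa$ and $G=(DX_t)^{-1}(DX_t)^{-T}$. Then $r\circ X_t=r_0/m$ and, as in \cite[Section 4]{A2}, equation \eqref{wave} for $U=u\circ X_t$ reads
\begin{equation}\label{lag}
\mathcal PU:=\p_t^2U+\frac{\p_tm}m\p_tU+\cL(t)U=0,\qquad \cL(t)=-\frac\kappa m\,r_0^{1-\sigma}\Div(r_0^\sigma G\nabla).
\end{equation}
Near $\Gamma_0$ we use charts $(z,y)\in\R^{d-1}\times[0,1)$ with $y=r_0$, and write $\p_d=\p_y$. In such a chart,
\[
\cL=\cL_g+y\,c\cdot\nabla,\qquad \cL_g=-y\,g^{ij}\p_i\p_j-\sigma g^{dj}\p_j,
\]
where $c$ and $g$ are smooth and $g$ is real, symmetric and positive definite. We extend $g$ to the half-space so that it is uniformly positive, with bounded derivatives.

\subsection{Weighted Sobolev spaces}
A norm $\|\cdot\|$ without subscript is that of $L^2(r_0^{\sigma-1})$ on $\Omega_0$, or of $L^2(y^{\sigma-1})$ on the half-space. Let $\cV^j=H^{j,(j+\sigma-1)/2}(\Omega_0)$. Smooth functions on $\overline\Omega_0$ are dense in $\cV^j$. We often use Hardy's inequality,
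\begin{equation}\label{hardy}
\|y^af\|\lesssim\|y^{a+1}\p_yf\|,\qquad a>-\sigma/2,
\end{equation}
for $f$ vanishing at large $y$. We also use the $J$-method description of the interpolation spaces: if $0<s<J$ and $\La$ runs over a geometric sequence, then
\begin{equation}\label{Jm}
\Big\|\sum F_\La\Big\|_{\cH^{2s}}^2\lesssim\sum\La^{4s}\big(\|F_\La\|_{\cH}+\La^{-2J}\|F_\La\|_{\cH^{2J}}\big)^2.
\end{equation}

\subsection{Functions of bounded frequency}
Let $\La\ge1$, and let $f$ be smooth on the closed half-space and supported in $y\le1$. We allow $f$ to take values in $\ell^2$. We write
\[
f=O_\La(M)\quad\text{if}\quad\|y^{j/2}\nabla^jf\|\le C_j\La^jM\ \text{ for all }j\ge0.
\]
By $P_L$ we denote a multiplier in $z$ with symbol $\psi(\xi/L)$, where $\psi$ is smooth and supported in $\frac12\le|\xi|\le2$.

\begin{lemma}\label{calc}
Let $f=O_\La(M)$.
\begin{enumerate}
\item[a)] $\nabla f$ and $y\nabla^2f$ are $O_\La(\La^2M)$.
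\item[b)] If $a$ is scalar or $\ell^2$-valued and $|\nabla^ja|\le C_j\La^j$ for all $j$, then $af=O_\La(M)$.
\item[c)] If $f$ has tangential frequency $|\xi|\approx L$, then $y\nabla f=O_\La(\La^2L^{-1}M)$ and $yf=O_\La(\La^2L^{-2}M)$.
\item[d)] If $a$ and all its derivatives are bounded, then $[a,P_L]f=O_\La(L^{-1}M)$.
\item[e)] $\|\nabla^jf\|_{L^2(dz\,dy)}\lesssim\La^{2j+\sigma-1}M$ for $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part a) follows from the product rule and \eqref{hardy}. Part b) follows from the product rule and $y^{j/2}\le y^{(j-i)/2}$. For c), write $f=\Div_z(\nabla_z\Delta_z^{-1}f)=\Delta_z(\Delta_z^{-1}f)$ and use a). For d), let $K_L$ be the kernel of $P_L$, so that
\[
[a,P_L]f=\int K_L(z')\big(a(z,y)-a(z-z',y)\big)f(z-z',y)\,dz'.
\]
Now use b) and $\int|z'||K_L(z')|\,dz'\lesssim L^{-1}$. In e), the region $y\ge\La^{-2}$ is covered by the definition. For $y\le\La^{-2}$, use a) and rescale the inequality
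\[
\|h\|_{L^2(0,1)}\lesssim\sum_{i\le J}\|y^{(\sigma-1)/2}h^{(i)}\|_{L^2(0,1)},\qquad J\ge\sigma/2,
\]
which follows by iterating Hardy's inequality.
\end{proof}

\section{A spectral analysis of the acoustic operators}\label{s:spec}

\subsection{Frozen coefficients}
Suppose that $g=g(t)$ is independent of $(z,y)$, uniformly positive, bounded and Lipschitz. For $\xi\in\R^{d-1}\setminus\{0\}$ define
\[
b=\frac1{g^{dd}}\sum_{j<d}g^{dj}\xi_j,\qquad \nu=\Big(\frac1{g^{dd}}\sum_{i,j<d}g^{ij}\xi_i\xi_j-b^2\Big)^{1/2}\approx|\xi|.
\]
After a Fourier transform in $z$, the operator $\cL_g$ becomes
\[
-g^{dd}\big[y(\p_y+ib)^2+\sigma(\p_y+ib)-\nu^2y\big].
\]
Let $\varphi_n^\alpha(y)=e^{-y}\mathrm L_n^{(\alpha)}(2y)$, where $\mathrm L_n^{(\alpha)}$ is the Laguerre polynomial; the identities we need are in \cite[Chapter 18]{DLMF}. For $\alpha>-1$ these functions form an orthogonal basis of $L^2(y^\alpha dy)$, with squared norms comparable to $\jn^\alpha$. By Laguerre's equation, our operator has the orthonormal eigenbasis and eigenvalues
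\begin{equation}\label{modes}
e_n(t,\xi,y)=\gamma_n\nu^{\sigma/2}e^{-iby}\varphi_n^{\sigma-1}(\nu y),\qquad\omega_n(t,\xi)^2=(2n+\sigma)g^{dd}\nu,
\end{equation}
where $\gamma_n\approx\jn^{(1-\sigma)/2}$.

\begin{lemma}\label{lagu}
Let $|\xi|\approx L$ and $\mu=\jn L$, so that $\omega_n^2\approx\mu$.
\begin{enumerate}
\item[a)] $\p_te_n$ is a combination of $e_{n-1},e_n,e_{n+1}$ with coefficients $O(\jn)$.
\item[b)] If $0\le i\le j$ and $-1<\gamma<\sigma+j-\frac32$, then
\[
L^{j-i}\|y^{\gamma/2}\p_y^ie_n\|_{L^2(dy)}\lesssim\jn^{-1/2}\mu^{j+(\sigma-\gamma-1)/2}.
\]
\item[c)] $\|y^{j/2}\nabla^jf\|\lesssim\|\cL_g^{j/2}f\|$ for smooth compactly supported $f$ on the closed half-space.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
\p_te_n=\frac{\p_t\nu}\nu\Big(y(\p_y+ib)+\frac\sigma2\Big)e_n-i(\p_tb)\,y\,e_n.
\]
The recurrence relations express $y\varphi_n^\alpha$ and $y\p_y\varphi_n^\alpha$ through $\varphi^\alpha_{n-1},\varphi^\alpha_n,\varphi^\alpha_{n+1}$ with coefficients $O(\jn)$. This gives a).

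Next, $\varphi_n^\alpha=\varphi_n^{\alpha+1}-\varphi_{n-1}^{\alpha+1}$ and $\p_y\varphi_n^\alpha=-\varphi_n^{\alpha+1}-\varphi_{n-1}^{\alpha+1}$. Hence $L^{j-i}\p_y^ie_n$ is a combination, with bounded coefficients, of the functions
\[
\gamma_nL^{j+\sigma/2}e^{-iby}\varphi_{n'}^{\sigma-1+j}(\nu y),\qquad n-j\le n'\le n.
\]
Their orthogonality in $L^2(y^{\sigma-1+j}dy)$ gives c). For b) we use the connection formula $\varphi_n^\alpha=\sum_{i\le n}\binom{\alpha-\gamma+i-1}{i}\varphi_{n-i}^\gamma$. When $-1<\gamma<\alpha-\frac12$, it yields
\[
\int_0^\infty|\varphi_n^\alpha|^2y^\gamma dy\lesssim\sum_{i\le n}\langle i\rangle^{2(\alpha-\gamma-1)}\langle n-i\rangle^\gamma\lesssim\jn^{2\alpha-\gamma-1}.
\]
It remains to take $\alpha=\sigma-1+j$.
\end{proof}

\subsection{Variable coefficients}
We regard $\cL(t)$ as the self-adjoint operator on $L^2(mr_0^{\sigma-1})$ with form domain $\cV^1$. The next lemma is standard (compare \cite{IT}), and we include a proof in the form we need.

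\begin{lemma}\label{ell}
For each integer $j\ge0$, the domain of $(1+\cL(t))^{j/2}$ is $\cV^j$. The norms are equivalent, uniformly in $t$.
\end{lemma}
\begin{proof}
This is clear for $j=0,1$. By \eqref{hardy}, $\cL$ maps $\cV^{j+2}$ to $\cV^j$. Let $f$ be smooth and supported in a boundary patch of size $\delta$, and let $\bar g$ be a value of $g$ there. Lemma \ref{lagu}c) gives
\[
\|f\|_{\cV^{j+2}}\lesssim\|\cL_{\bar g}f\|_{\cV^j}\lesssim\|\cL f\|_{\cV^j}+\delta\|f\|_{\cV^{j+2}}+C_\delta\|f\|_{\cV^{j+1}}.
\]
Take $\delta$ small. A partition of unity, interior elliptic estimates and induction on $j$ give the equivalence of the norms on $C^\infty(\overline\Omega_0)$.

The embedding $\cV^1\subset\cV^0$ is compact, by \eqref{hardy} with a small negative $a$. It therefore remains to show that each eigenfunction $f$ is smooth up to the boundary. In a chart it is a weak solution of $-\p_i(y^\sigma\tilde g^{ij}\p_jf)=\tilde c\,y^{\sigma-1}f$, with smooth coefficients and no flux through $y=0$. Difference quotients show that all its tangential derivatives are locally in $\cV^1$. Integrating in $y$, we get
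\[
\tilde g^{dj}\p_jf=-\mathcal T\Big(\tilde cf+y\sum_{i<d}\p_i(\tilde g^{ij}\p_jf)\Big),\qquad\mathcal Th=\int_0^1\tau^{\sigma-1}h(z,\tau y)\,d\tau.
\]
Here $\|\p^\alpha\mathcal Th\|\lesssim\|\p^\alpha h\|$ and $\mathcal Ty\p_y=1-\sigma\mathcal T$. Induction on the number of normal derivatives puts all derivatives of $f$ in $\cV^0$, so $f$ is smooth.
\end{proof}

Constants solve \eqref{wave}, so we may assume that $u_0$ has weighted mean zero. For dyadic $\La\ge1$ let $\Pi_\La=\mathbf 1_{[\La,2\La)}(\sqrt{1+\cL(0)})$. Let $U_\La$ be the solution of \eqref{lag} with data $\Pi_\La(u_0,u_1)$, and put $M_\La=\|\Pi_\La u_0\|+\La^{-1}\|\Pi_\La u_1\|$.

\begin{lemma}\label{dyadic}
For all $j\ge0$, $s\ge0$ and $t\in[0,T]$,
\begin{gather}
\|U_\La(t)\|_{\cV^j}+\La^{-1}\|\p_tU_\La(t)\|_{\cV^j}\lesssim_j\La^jM_\La,\label{prop}\\
\sum_\La(\La^{2s+1}M_\La)^2\lesssim\|(u_1,\nabla u_0)\|_{\cH^{2s}}^2.\label{data}
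\end{gather}
\end{lemma}
\begin{proof}
Let $\mathcal A=1+\cL(t)$ and $Q_j(t,f)=\langle\mathcal A^jf,f\rangle$, with the inner product of $L^2(mr_0^{\sigma-1})$. We claim that $|\p_tQ_j|\lesssim Q_j$ for $j\ge-1$. For $j\ge0$ this follows from Lemma \ref{ell}, because $\p_t\mathcal A$ maps $\cV^{i+2}$ to $\cV^i$. For $j=-1$ it follows from $Q_{-1}(t,f)=\sup_h|\langle f,h\rangle|^2/Q_1(t,h)$. Multiplication by a smooth function is bounded for each of these forms.

Now differentiate $E_j=Q_j(t,\p_tU)+Q_{j+1}(t,U)$ along a solution. The principal terms cancel, and $|E_j'|\lesssim E_j$. To justify the computation, and to see that smooth data give smooth solutions, first make the coefficients piecewise constant in time with step $\tau$. Each jump changes $E_j$ by a factor $1+O(\tau)$, and we can let $\tau\to0$. Since $E_j(0)\lesssim\La^{2j+2}M_\La^2$ for $U_\La$, we obtain \eqref{prop}.

For \eqref{data}, write $\cL(0)=\kappa\nabla^*\nabla$, where $\nabla^*w=-r_0\Div w-\sigma\nabla r_0\cdot w$. At $t=0$, the map $(u_1,w)\mapsto(u_1,\mathcal A^{-1/2}\nabla^*w)$ is bounded from $\cH^{2j}$ to $D(\mathcal A^j)^2$. This holds by duality for $j=0$, and for $j\ge1$ because $\nabla^*$ maps $H^{2j,j+\sigma/2}$ to $\cV^{2j-1}$. Interpolate, take $w=\nabla u_0$, and use the spectral gap of $\cL(0)$ on functions of mean zero.
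\end{proof}

\section{Gallery modes and counterexamples}\label{s:counter}

We first prove the necessity in Theorem \ref{main}. Assume \eqref{str}; we may take $s>0$. Choose a boundary chart in which $g(0,0,0)$ is a multiple of the identity, and a cutoff $\zeta$ in this chart that equals $1$ near the origin. By Poincar\'e's inequality and the energy estimate, \eqref{str} also bounds $\nabla u$ in $L^qL^p$. It therefore bounds the Hessian of $U$ in the chart. If $U$ solves \eqref{lag} with the same data as a given function $V$, then
\begin{equation}\label{err}
\|r_0^{1/2}\nabla(U-V)(t)\|\lesssim\int_0^t\|\mathcal PV\|\,dt'.
\end{equation}

\subsection{Concentration at a point}
Let $\hat f\in C_c^\infty(\R^{d-1}\setminus\{0\})$. By \eqref{modes} with $n=0$, there is $c>0$ such that $V=e^{ict|D|^{1/2}-y|D|}f$ solves $(\p_t^2+\cL_{g(0,0,0)})V=0$. Put $V^\lambda=\zeta\,V(\lambda t,\lambda^2z,\lambda^2y)$, and let $U^\lambda$ solve \eqref{lag} with the same data.

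Fix $T_1>0$. For $t\le T_1/\lambda$, Taylor expansion of the coefficients gives $\|\mathcal PV^\lambda\|\lesssim_{f,T_1}\lambda^{2-d-\sigma}$, which is also the size of the energy norm of $V^\lambda$. By \eqref{err} the relative error in energy is $O(1/\lambda)$. So the gradient of $U^\lambda(t/\lambda,z/\lambda^2,y/\lambda^2)$ converges to $\nabla V$ in distributions on $\{t>0,\ y>0\}$. Applying \eqref{Jm} to the Littlewood--Paley pieces of $f$, we also get
\[
\limsup_{\lambda\to\infty}\lambda^{d+\sigma-2-2s}\|(\p_tV^\lambda,\nabla V^\lambda)(0)\|_{\cH^{2s}}\lesssim\|f\|_{\dot H^{s+(1-\sigma)/2}}.
\]
Let $2s^0=d+2+\sigma-\frac{2d}p-\frac1q$. By \eqref{str} and weak lower semicontinuity,
\[
\|\nabla^2V\|_{L^q(\R_+;L^p)}\lesssim\liminf_{\lambda\to\infty}\lambda^{2s-2s^0}\|f\|_{\dot H^{s+(1-\sigma)/2}}.
\]
Hence $s\ge s^0$.

For an exceptional pair we have $s^0=s_{q,p}$. Suppose that $s=s^0$. Letting $y\to0$ in $\p_y^2V$ and putting $h=|D|^2f$, we find
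\begin{equation}\label{flat}
\|e^{ict|D|^{1/2}}h\|_{L^q(\R_+;L^\infty)}\lesssim\|h\|_{\dot H^{\frac{d-1}2-\frac1{2q}}(\R^{d-1})}.
\end{equation}
For $q=\infty$ this is the false embedding $\dot H^{(d-1)/2}\subset L^\infty$. For $q=2$ we use the argument of \cite{GLNY}. Let $Y_t$ be the stable process with $\mathbb Ee^{i\xi\cdot(Y_t-Y_{t'})}=e^{-|t-t'||\xi|^{1/2}}$. Evaluating \eqref{flat} along a path and dualizing, we get
\[
\int\Big|\int_0^1e^{ict|\xi|^{1/2}+i\xi\cdot Y_t}dt\Big|^2|\xi|^{\frac12-(d-1)}d\xi\le C,
\]
with $C$ independent of the path. The expectation of the square is asymptotic to $\frac2{1+c^2}|\xi|^{-1/2}$ as $|\xi|\to\infty$. The expected integral thus diverges, a contradiction.

\subsection{A travelling packet}
Let $\omega_0,\nu,b$ correspond to $g(t,0,0)$. For $0\ne\chi\in C_c^\infty(\R^{d-1})$ and large $\La$, put
\[
V=\zeta\int e^{iz\cdot\xi+i\int_0^t\omega_0(t',\xi)dt'}e^{-(\nu+ib)(t,\xi)y}\chi(\eta)\,d\eta,\qquad\xi=\La^2\mathbf e_1+\La^{3/2}\eta.
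\]
Since $\omega_0$ is homogeneous of degree $\frac12$, the phase is affine in $\eta$ up to an error with bounded derivatives. Thus
\[
V=\zeta e^{i\La^2z_1+i\La\vartheta(t)}\Psi\big(t,\La^{3/2}(z-z(t)),\La^2y\big),\qquad|z(t)|\lesssim\La^{-1},
\]
where $\vartheta$ is real and $\Psi(t)$ is bounded in the Schwartz class, uniformly in $t$ and $\La$. The packet occupies a volume $\mathsf v=\La^{-\frac32(d-1)-2}$, and $\|V\|\lesssim M:=\La^{1-\sigma}\mathsf v^{1/2}$. Its data have $\cH^{2s}$ norm $O(\La^{2s+1}M)$.

The terms of order $\La^2$ cancel in $(\p_t^2+\cL_{g(t,0,0)})V$, and $|g-g(t,0,0)|\lesssim|z|+y$. Therefore $\|\mathcal PV\|\lesssim\La M$. Let $U$ be the solution with the data of $V$. Take $\varphi=\overline V\chi_1(\La^2y)$, where $0\le\chi_1\in C_c^\infty(1,2)$ is nonzero. Integration by parts, Plancherel's theorem and \eqref{err} give
\[
\Big|\int\p_1^2V\,\varphi\Big|\gtrsim\La^4\mathsf v,\qquad\Big|\int\p_1^2(U-V)\,\varphi\Big|\lesssim\La^\sigma\cdot t\La M\cdot\La^2\mathsf v^{1/2}=t\La^4\mathsf v.
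\]
Consequently $\|\nabla^2U(t)\|_{L^p}\gtrsim\La^4\mathsf v^{1/p}$ on a time interval independent of $\La$. Now \eqref{str} forces $2s\ge d+2+\sigma-\frac{2d}p-\frac\beta2$. This completes the proof of necessity.

\subsection{The proof of Theorem \ref{rough}}
On any irrotational background, Galilean invariance provides the finite energy solution
\[
u=x_j-tv_j,\qquad D_tu=t\,\p_jr,
\]
of \eqref{wave}, as one checks by differentiating the first equation in \eqref{euler}. Its data $(u_1,\nabla u_0)=(0,\mathbf e_j)$ belong to every $\cH^{2s}$. After a translation in time, it thus suffices to find a solution on $[-T,T]$ such that $\nabla^2v_j\notin L^qL^p$ on any neighborhood of $t=0$.

Let $\theta=2k-2k_0$, and choose $1<\theta_-<\theta<\theta_+<3$ close to $\theta$, with $\theta_-\neq2$. On the unit ball take $r_0=1-|x|^2$ and $v_0=\nabla|x-x_0|^{(3+\theta_+)/2}$, where $|x_0|=1$. The dyadic piece of $(0,v_0)$ at $|x-x_0|\approx\La^{-2}$ has $\cH^{2i}$ norm $O(\La^{2i-2k_0-\theta_+})$. So $(r_0,v_0)\in\bH^{2k}$ by \eqref{Jm}. By \cite[Theorem 2]{IT} and time reversal, there is a solution in $C([-T,T];\bH^{2k})$. It is irrotational by Kelvin's theorem, and it is bounded in $C^{1+\theta_-/2}\times C^{(1+\theta_-)/2}$ by Sobolev embedding.

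Let $x(t)$ be the trajectory of $x_0$. Choose $j$ and a test function $\varphi$, supported in a closed ball inside the open tangent half-space at $x_0$, which annihilates affine functions but not $\p_j|x|^{(3+\theta_+)/2}$. For small $t$ and $\eta$, define
\[
F(t)=\int v_j(t,x(t)+\eta x)\varphi(x)\,dx.
\]
Then $|F(0)|=c\,\eta^{(1+\theta_+)/2}$ with $c>0$. The derivative $F'$ is the same integral with $v_j$ replaced by $-\p_jr-(v-v(t,x(t)))\cdot\nabla v_j$. This function is affine up to $O(\eta^{\theta_-/2})$ on the region of integration, so $|F'|\lesssim\eta^{\theta_-/2}$. Hence $|F(t)|\ge\frac12|F(0)|$ for $|t|\ll\eta^{(1+\theta_+-\theta_-)/2}$.

On the other hand, Poincar\'e's inequality gives $|F(t)|\lesssim\eta^{2-d/p}\|\nabla^2v_j(t)\|_{L^p}$. On the time interval just found, we conclude that
\[
\|\nabla^2v_j\|_{L^qL^p}\gtrsim\eta^{\frac12\left(\theta_+-3+\frac{2d}p+\frac{1+\theta_+-\theta_-}q\right)}.
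\]
The exponent is negative when $\theta_\pm$ are close enough to $\theta$. Let $\eta\to0$. \qed

\section{The proof of the Strichartz estimates}\label{s:proof}

In the first two subsections $(q,p)$ is admissible and not exceptional, $p>2$, and $s=s_{q,p}$. Thus
\begin{equation}\label{expo}
2s+1=2\beta+4+\sigma-\frac2p-\frac1q.
\end{equation}

\subsection{A single mode}
Consider families $a_{L,l}(t,z)\ge0$, indexed by dyadic $L$ and $l\in\mathbb Z^{d-1}$. For a time interval $I$ we define
\[
\|a\|_{Y(I)}=\begin{cases}\big(\sum_{L,l}\|a_{L,l}\|^2_{L^q(I;L^p)}\big)^{1/2},&p<\infty,\\[2pt] \big\|\sum_L\sup_la_{L,l}\big\|_{L^q(I;L^\infty)},&p=\infty.\end{cases}
\]

\begin{lemma}\label{single}
Fix $n$ and a sign, and write $\mu=\jn L$. Let $g_{L,l}(t)$ be uniformly positive, bounded and Lipschitz, and let $\omega_{L,l}$ be the corresponding symbol $\omega_n$. Let $W_{L,l}(t,z)$ take values in a Hilbert space $\cK_L$ and have frequencies in $L/4\le|\xi|\le4L$. Put $H_{L,l}=(\p_t\mp i\omega_{L,l}(t,D))W_{L,l}$. If $|I|\le c$, then
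\[
\big\||W|\big\|_{Y(I)}\lesssim\int_I\Big(\sum_{L,l}L^{2\beta}\mu^{-1/q}\big(|I|^{-2}\|W_{L,l}\|_{L^2_z}^2+\|H_{L,l}\|^2_{L^2_z}\big)\Big)^{1/2}dt.
\]
Neither $c$ nor the implicit constant depends on $n$.
\end{lemma}
\begin{proof}
Use Duhamel's formula from a time $t_0$ and average over $t_0\in I$. It then suffices to show that $f\mapsto(|S_{L,l}(t)f_{L,l}|)$ is bounded from $\ell^2L^2$ to $Y(I)$, uniformly in $t_0$. Here
\[
S_{L,l}(t)=L^{-\beta}\mu^{\frac1{2q}}e^{\pm i\int_{t_0}^t\omega_{L,l}(t',D)dt'}\tilde\psi(D/L),
\]
and $\tilde\psi$ is an annular cutoff. Up to a constant factor, the phase of $S_{L,l}(t)S_{L,l}(t')^*$ is the average over $[t',t]$ of the fourth root of a positive quadratic form in $\xi$. On the unit annulus such averages are bounded in $C^\infty$. Their gradients are bounded below, by homogeneity. Their Hessians are uniformly nondegenerate if $c$ is small, since the Hessian of $|\xi|^{1/2}$ is nondegenerate. Put $\tau=\mu^{1/2}|t-t'|$. Stationary and nonstationary phase bound the kernel by
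\begin{equation}\label{ker}
CL^{d-1-2\beta}\mu^{1/q}\Big(\langle\tau\rangle^{-d}+\langle\tau\rangle^{-\frac{d-1}2}\mathbf 1_{\{L|z-z'|\approx\tau\}}\Big).
\end{equation}

For $p<\infty$ we rescale and apply the theorem of Keel and Tao \cite{KT}. It states that uniformly $L^2$-bounded operators with $\|S(t)S(t')^*\|_{L^1\to L^\infty}\lesssim\langle t-t'\rangle^{-(d-1)/2}$ map $L^2$ to $L^qL^p$ for all admissible pairs with $p<\infty$. The bound extends to Hilbert-valued functions by Minkowski's inequality.

For $p=\infty$ we have $2\beta=d-1$, $0<2/q<1$ and $2/q\le\frac{d-1}2$. Since $\mu^{1/q}=|t-t'|^{-2/q}\tau^{2/q}$, the sum of \eqref{ker} over dyadic $L$ is $O(|t-t'|^{-2/q})$. Indeed, the first terms are summable in $\tau$, and the condition $L|z-z'|\approx\tau$ holds for only $O(1)$ values of $L$. Linearize the $Y$ norm by choosing measurable $z(t)$, indices $l_L(t)$ and unit vectors $\mathsf e_L(t)\in\cK_L$. The resulting operator is
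\[
Tf(t)=\sum_L\big\langle(S_{L,l_L(t)}(t)f_{L,l_L(t)})(z(t)),\mathsf e_L(t)\big\rangle.
\]
Only equal indices $(L,l)$ interact in $TT^*$, so its kernel is $O(|t-t'|^{-2/q})$. The Hardy--Littlewood--Sobolev inequality finishes the proof.
\end{proof}

\subsection{Freezing the coefficients}
We return to the variable matrix $g(t,z,y)$. We call $f$ a \emph{wave of frequency $\La$ and size $M$} if, uniformly for $t\in[0,T]$,
\[
f=O_\La(M),\qquad\p_tf=O_\La(\La M),\qquad(\p_t^2+\cL_g)f=O_\La(\La M).
\]

\begin{proposition}\label{key}
Let $N\ge1$. For finitely many dyadic $L\ge N$, let $f_L$ be a wave of frequency $\La=\La_L=\sqrt{NL}$ and size $M_L$. Then
\[
\Big\|\sum_L\nabla^2P_Lf_L\Big\|_{L^q([0,T];L^p)}\lesssim N^{\frac1q-\beta}\Big(\sum_L(\La_L^{2s+1}M_L)^2\Big)^{1/2}.
\]
\end{proposition}
\begin{proof}
Note that $N\le\La\le L$.

\emph{Step 1: localization.} Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $[0,1]^{d-1}$ and with $\hat\chi$ supported in $|\xi|\le\frac14$. Set
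\[
\chi_l=\chi(\La z-l),\qquad w_L=P_Lf_L,\qquad w_{L,l}=\chi_lw_L,\qquad g_{L,l}(t)=g(t,l/\La,0).
\]
Let $\mathbf D=(\nabla^2,L\nabla,L^2)$. On the cube $\La z-l\in[0,1]^{d-1}$ we can divide by $\chi_l$, and we get $|\nabla^2w_L|\lesssim|\mathbf Dw_{L,l}|$. Using also the Littlewood--Paley inequality in $z$ when $p<\infty$, we obtain
\begin{equation}\label{toY}
\Big\|\sum_L\nabla^2w_L\Big\|_{L^q(I;L^p)}\lesssim\Big\|\big(\|\mathbf Dw_{L,l}\|_{L^p_y}\big)_{L,l}\Big\|_{Y(I)}.
\end{equation}

Let $F_{L,l}=(\p_t^2+\cL_{g_{L,l}})w_{L,l}$. We claim that, as $\ell^2_l$-valued functions,
\begin{equation}\label{frozen}
w_{L,l}=O_\La(M_L),\qquad\p_tw_{L,l}=O_\La(\La M_L),\qquad F_{L,l}=O_\La(N\La M_L).
\end{equation}
The first two bounds follow from Lemma \ref{calc}b). For the third, write
\[
F_{L,l}=\chi_l(\p_t^2+\cL_g)w_L+[\cL_{g_{L,l}},\chi_l]w_L+\chi_l(\cL_{g_{L,l}}-\cL_g)w_L,
\]
and apply Lemma \ref{calc} to each term. By a) and d), the first has size $(\La+N)M_L$. The second consists of the terms $\nabla\chi_l\,y\nabla w_L$, $\nabla\chi_l\,w_L$ and $\nabla^2\chi_l\,yw_L$. By b) and c), their sizes are $\La NM_L$, $\La M_L$ and $N^2M_L$.

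In the third term, $g-g_{L,l}$ multiplies $y\nabla^2w_L$ and $\nabla w_L$. These have size $\La^2M_L$ and tangential frequency $L$. Write $g-g_{L,l}=(g(t,z,0)-g_{L,l})+y\tilde g$ with $\tilde g$ smooth. The sequence $\La\chi_l(g(t,z,0)-g_{L,l})$ satisfies the hypothesis of b), so the first part contributes $\La M_L$. By c), the second part contributes $\La^4L^{-2}M_L=N^2M_L$. This proves \eqref{frozen}.

\emph{Step 2: the equations for the modes.} Fix $(L,l)$ and drop these indices. Let $c_n,d_n,F_n$ be the coefficients of $\hat w,\p_t\hat w,\hat F$ in the basis $e_n(t,\xi,\cdot)$ of $g_{L,l}(t)$. Put $a_n^\pm=c_n\mp i\omega_n^{-1}d_n$. We have
\[
\p_tc_n=d_n+\langle\hat w,\p_te_n\rangle,\qquad\p_td_n=-\omega_n^2c_n+F_n+\langle\p_t\hat w,\p_te_n\rangle.
\]
Lemma \ref{lagu}a) and $|\p_t\omega_n|\lesssim\omega_n$ now give
\begin{equation}\label{half}
|(\p_t\mp i\omega_n)a_n^\pm|\lesssim\mu^{-1/2}|F_n|+\jn\sum_{|n'-n|\le1}\big(|c_{n'}|+\mu^{-1/2}|d_{n'}|\big).
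\end{equation}
Define $\theta_n=\jn/N=\mu/\La^2$, which does not depend on $L$, and
\[
Z_{L,l,n}(t)=(N\La)^{-1}\|F_n\|_{L^2_\xi}+\sum_{|n'-n|\le1}\big(\|c_{n'}\|_{L^2_\xi}+\La^{-1}\|d_{n'}\|_{L^2_\xi}\big).
\]
By Lemma \ref{calc}a), the bounds \eqref{frozen} persist when we apply powers of $\La^{-2}\cL_{g_{L,l}}$. Parseval's identity therefore shows that, for every $J$,
\begin{equation}\label{Z}
\sum_{l,n}(1+\theta_n)^{2J}Z_{L,l,n}(t)^2\lesssim_JM_L^2.
\end{equation}

\emph{Step 3: summation.} We have $\mathbf Dw=\frac12\sum_{n,\pm}W_n^\pm$, where $\widehat W_n^\pm=a_n^\pm\,\mathbf De_n$ and $\nabla_z$ acts on $e_n$ as $i\xi$. We view $W_n^\pm$ as a function of $(t,z)$ with values in the Hilbert space with norm
\[
|h|_{\cK}^2=\mu^{1-\frac2p}\|h\|^2_{L^2(dy)}+\mu^{-1-\frac2p}\|\p_yh\|^2_{L^2(dy)}\gtrsim\|h\|^2_{L^p(dy)}.
\]
Lemma \ref{lagu}b) with $\gamma=0$ and $j=2,3$, together with Lemma \ref{lagu}a), gives
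\[
|\mathbf De_n|_\cK+\jn^{-1}|\p_t\mathbf De_n|_\cK\lesssim\jn^{-1/2}\mu^{2+\frac\sigma2-\frac1p}.
\]
Let $H_n^\pm=(\p_t\mp i\omega_n(t,D))W_n^\pm$. Combining the last bound with \eqref{half} and \eqref{expo}, we get
\[
L^\beta\mu^{-\frac1{2q}}\big(N\|W_n^\pm\|_{L^2_z\cK}+\|H_n^\pm\|_{L^2_z\cK}\big)\lesssim N^{1-\beta}\La^{2s+1}\jn^{-1/2}\theta_n^{\alpha}(1+\theta_n)^{3/2}Z_{L,l,n},
\]
where $\alpha=\frac32+\frac\sigma2-\frac1p-\frac1{2q}>0$. For large $J$,
\[
\sum_n\jn^{-1}\theta_n^{2\alpha}(1+\theta_n)^{3-2J}\lesssim1
\]
uniformly in $N$. Take $|I|\approx1/N$ with $|I|\le c$, and apply Lemma \ref{single} for each $n$ and each sign. Sum over $n$ using the Cauchy--Schwarz inequality and \eqref{Z}. This bounds the right side of \eqref{toY} by
\[
CN^{-\beta}\Big(\sum_L(\La_L^{2s+1}M_L)^2\Big)^{1/2}.
\]
Covering $[0,T]$ by $O(N)$ such intervals gives the factor $N^{1/q}$.
\end{proof}

\subsection{The end of the proof of Theorem \ref{main}}
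Let $s=s_{q,p}$ and $\mathsf c_\La=\La^{2s+1}M_\La$. For part a), by \eqref{data}, it suffices to bound finite sums $\sum\zeta U_\La$ in $L^qW^{2,p}$ by $\|\mathsf c\|_{\ell^2}$, where $\zeta$ belongs to a partition of unity on $\overline\Omega_0$.

If $\zeta$ is supported in the interior, \eqref{prop} and the Gagliardo--Nirenberg inequality give $\|\zeta U_\La\|_{W^{2,p}}\lesssim\La^{2+d/2-d/p}M_\La$. The exponent is less than $2s+1$, so these bounds can be summed.

If $\zeta$ is supported in a boundary chart, then $f_\La=\zeta U_\La$ is a wave of frequency $\La$ and size $M_\La$. This follows from \eqref{prop}, because $(\p_t^2+\cL_g)f_\La$ is a smooth combination of $\p_tU_\La$, $y\nabla U_\La$ and $U_\La$, and $y\nabla$ maps $\cV^{j+1}$ to $\cV^j$. By Poincar\'e's inequality we need only estimate the Hessian.

\emph{Admissible, nonexceptional pairs with $p>2$.} Take a tangential Littlewood--Paley decomposition $1=P_{<\La}+\sum_{L\ge\La}P_L$. By Bernstein's inequality in $z$, Sobolev's inequality in $y$, Lemma \ref{calc}e) and \eqref{expo},
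\[
\|\nabla^2P_{<\La}f_\La\|_{L^p}\lesssim\La^{\beta+4+\sigma-2/p}M_\La\le\La^{-\beta/2}\mathsf c_\La,
\]
which is summable.

Group the remaining terms according to the dyadic number $N=\La^2/L$. By Proposition \ref{key}, a group with $N\ge1$ contributes $O(N^{-\beta/2}\|\mathsf c\|_{\ell^2})$. For $N<1$ write
\[
P_Lf_\La=N^{2J}\tilde P_L\tilde f_\La,\qquad\tilde P_L=(L^{-2}\Delta_z)^{-J}P_L,\qquad\tilde f_\La=(\La^{-4}\Delta_z)^Jf_\La.
\]
By Lemma \ref{calc}, $\tilde f_\La$ is a wave of frequency $\La$ and size $M_\La$. It is then also a wave of the larger frequency $\sqrt L=N^{-1/2}\La$. Proposition \ref{key}, with $1$ in place of $N$, bounds this group by $CN^{2J-s-1/2}\|\mathsf c\|_{\ell^2}$. For large $J$ the sum over all $N$ converges.

\emph{Nonadmissible pairs with $p>2$.} The pair $(2/\beta,p)$ is admissible and not exceptional, and it has the same index $s_{q,p}$. Since $2/\beta>q$, H\"older's inequality in time applies.

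\emph{The case $p=2$.} Here $2s+1=3+\sigma$. Lemma \ref{calc}e) gives $\La^2\|\nabla f_\La\|_{L^2}+\La^{-2}\|\nabla f_\La\|_{H^2}\lesssim\mathsf c_\La$. By the $J$-method for the usual Sobolev spaces, $\|\sum\nabla f_\La\|_{H^1}\lesssim\|\mathsf c\|_{\ell^2}$ at each time.

\emph{Exceptional pairs.} For $(2,\infty)$ and any index above $s_{2,\infty}$, use a pair $(q,\infty)$ with $q>2$ close to $2$. For $(\infty,\infty)$, Lemma \ref{calc}e) and the Gagliardo--Nirenberg inequality give $\|\nabla^2f_\La\|_{L^\infty}\lesssim\mathsf c_\La$. This is summable when the data have any regularity above $s_{\infty,\infty}$. \qed

\medskip
For the next section we record a first order estimate with constant coefficients.

\begin{lemma}\label{const}
Let $g$ be constant and $\Pi_{\le\lambda}=\mathbf 1_{[0,\lambda^2]}(\cL_g)$. If $(q,\infty)$ is admissible, $2<q\le\infty$ and $|I|\le c$, then
\[
\|\nabla\cL_g^{-1/2}e^{\pm it\sqrt{\cL_g}}\Pi_{\le\lambda}f\|_{L^q(I;L^\infty)}\lesssim\lambda^{d+\sigma-1/q}\|f\|.
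\]
Moreover, $\|\nabla(1-\Pi_{\le\lambda})f\|_{L^\infty}\lesssim\lambda^{d+\sigma+1-2j}\|\cL_g^jf\|$ when $2j>d+\sigma+1$.
\end{lemma}
\begin{proof}
This time use the norm
\[
|h|_\cK^2=\mu^{1/2}\|y^{-1/4}h\|^2_{L^2(dy)}+\mu^{-1/2}\|y^{1/4}\p_yh\|^2_{L^2(dy)}\ge\|h\|_{L^\infty}^2.
\]
Lemma \ref{lagu}b), with $(j,\gamma)=(1,-\frac12)$ and $(2,\frac12)$, gives $|\nabla e_n|_\cK\lesssim\jn^{-1/2}\mu^{1+\sigma/2}$. Let $f_{L,n}$ be the part of $f$ in mode $n$ with $|\xi|\approx L$. By Lemma \ref{single}, or by Bernstein's inequality if $q=\infty$, it contributes at most
\[
CL^{\frac{d-1}2}\jn^{-1/2}\mu^{\frac12(1+\sigma-\frac1q)}\|f_{L,n}\|.
\]
Sum over $\jn\lesssim\lambda^2/L$ by the Cauchy--Schwarz inequality, and then over $L\in2^{\mathbb Z}$ with $L\lesssim\lambda^2$. The second assertion follows by summing the case $q=\infty$ over the dyadic spectral blocks above $\lambda$.
\end{proof}

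\section{Rough irrotational solutions}\label{s:nl}

We now prove Theorem \ref{nonlinear}. We solve the equations with regularized data, and apply Lemma \ref{const} locally to the differences of consecutive solutions.

\subsection{Regularized solutions}
We use three facts from \cite{IT}; the estimates in them are also recalled in \cite[Section 2]{A2}. The distance between two states is
\[
\mathcal D=\int_{\Omega_1\cap\Omega_2}(r_1+r_2)^{\sigma-1}\big((r_1-r_2)^2+\kappa(r_1+r_2)|v_1-v_2|^2\big)\,dx.
\]

\emph{Regularization} \cite[Section 2]{IT}. Given a large integer $J$, there are linear smoothing operators $\Psi^h$ with the following properties, for indices up to $2J+1$. The norm of $\Psi^h:\cH^{a}\to\cH^{a'}$ is $O(2^{h(a'-a)})$ for $a'\ge a$. The same bound holds for $\Psi^{h+1}-\Psi^h$ when $0\le a'\le a$. In the target space, the defining function may be changed by $o(2^{-2h})$. We apply these operators to $(r_0,0)\in\cH^{2k}$ and to $(\phi_0,0)\in\cH^{2k+1}$. For $h\ge h_0$, this produces irrotational states $(r_0^h,v_0^h)=(\Psi^hr_0,\nabla\Psi^h\phi_0)$ on $\{r_0^h>0\}$. They converge to the data in $C^1\times C^{1/2}$, and they satisfy
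\begin{equation}\label{reg}
\|(r^h,v^h)\|_{\cH^{2j}}\lesssim2^{2h(j-k)}\quad(k\le j\le J),\qquad\mathcal D\big((r^h,v^h),(r^{h+1},v^{h+1})\big)\lesssim2^{-4hk}.
\end{equation}

\emph{Propagation} \cite[Theorem 3 and the remark after it, Lemma 4.2, Proposition 4.3]{IT}. Suppose that, in each chart of a fixed finite cover of the boundary, $\nabla r$ stays close to a fixed nonzero vector and $v$ stays small in $\dot C^{1/2}$. If $\int_0^TB\,dt\lesssim1$, then the $\cH^{2j}$ norms of a regular solution grow at most by a constant factor. So does the distance between two such solutions.

\emph{Continuation} \cite[Theorems 2 and 4]{IT}. Solutions in $\bH^{2J}$ exist locally. They can be continued as long as the preceding conditions hold and the boundary does not touch itself.

By propagation, we may lower $k$ and assume that $\theta=2k-2k_0<1$. Our hypothesis allows us to fix $2<q<\infty$ such that $(q,\infty)$ is admissible and
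\begin{equation}\label{gain}
\delta_0:=\theta+\frac1{2q}-1>0;
\end{equation}
we take $q=4$ if $d=2$, and $q$ close to $2$ otherwise. We then choose, in this order, $\epsilon\ll\delta_0$, an integer $K\gg1/\epsilon$, an integer $J\gg K$, a small $\epsilon_0$, and a large $h_0$.

Let $(r^h,v^h)$ be the solution with data $(r_0^h,v_0^h)$, in the domain $\Omega^h_t$. Then $v^h=\nabla\phi^h$, where $\p_t\phi^h+\frac12|v^h|^2+r^h=0$. Define
\[
\cB^h(t)=1+\|v^h\|_{W^{1,\infty}}+\|\nabla r^h\|_{C^{1/2}}+\|r^h\nabla^2v^h\|_{L^\infty}+\|(r^h)^{1/2}\nabla^2r^h\|_{L^\infty}.
\]
We assume that the solutions with $h_0\le h\le h_1$ exist on $[0,T]$ and satisfy the bootstrap bound
\begin{equation}\label{boot}
\int_0^T\cB^h\,dt\le\epsilon_0.
\end{equation}
Each flow map then differs from the identity by $O(\epsilon_0)$ in Lipschitz norm. We also have
\begin{equation}\label{gradr}
D_t\nabla r=-\nabla v\cdot\nabla r-\kappa(\Div v)\nabla r-\kappa r\nabla\Div v,\qquad D_tv=-\nabla r.
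\end{equation}
So, along the flow, $\nabla r^h$ changes by $O(\epsilon_0)$ in $L^\infty$, and $v^h$ by $O(\epsilon_0)$ in $C^{1/2}$. All the boundaries are therefore Lipschitz graphs in a fixed family of charts, and the conditions for propagation and continuation hold. In particular, \eqref{reg} holds throughout $[0,T]$. All constants below are independent of $h$, $h_1$ and $T$.

\subsection{Bounds at a fixed time}
Fix $h<h_1$ and write
\[
\La=2^h,\quad(r,v)=(r^h,v^h),\quad\varsigma=r^{h+1}-r^h,\quad\psi=\phi^{h+1}-\phi^h,\quad w=\nabla\psi,\quad\cB=\cB^h+\cB^{h+1}.
\]
On $\Omega'=\Omega_t^h\cap\Omega_t^{h+1}$, let $\delta$ be the distance to $\p\Omega'$, and put $R=\delta+\La^{-2}$ and $\ell=\La^{-1}R^{1/2}$. Cover $\Omega'$ by boundedly overlapping Lipschitz cells $Q\subset\Omega'$ of diameter comparable to $\ell$, on which $R$ is essentially constant. Each cell contains a ball $Q'$ of comparable size on which $\delta\approx R$.

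\begin{lemma}\label{fixed}
For $0\le i\le K$ we have
\begin{equation}\label{cells}
\sum_Q|Q|\sup_Q\big(R^{\sigma-1}|\ell^i\nabla^i\varsigma|^2+R^\sigma|\ell^i\nabla^iw|^2\big)\lesssim\La^{-4k}.
\end{equation}
In particular,
\begin{equation}\label{pt}
|\varsigma|\lesssim\La^{-2-\theta},\qquad\La^2|w|+|\nabla w|+\La|\nabla\varsigma|\lesssim\La^{1-\theta}(\La^2R)^{-1/2}.
\end{equation}
The two boundaries are within $O(\La^{-2-\theta})$ of each other, so $R\approx r+\La^{-2}$. With this meaning of $R$, we have throughout $\Omega^h_t$
\begin{equation}\label{back}
\ell^i\big(|\nabla^iv|+|\nabla^{i+1}r|\big)\lesssim1,\qquad\ell^i|\nabla^{i+1}v|\lesssim\cB+\La^{1-\theta}.
\end{equation}
The same bounds hold for $(r^{h+1},v^{h+1})$.
\end{lemma}
\begin{proof}
Let $a=\frac{\sigma-1}2$ or $a=\frac\sigma2$. Rescale $Q$ to unit size and apply the inequalities of Hardy, Sobolev and Poincar\'e. Since $\ell^{2}/R=\La^{-2}$, for each $f$ there is a polynomial $\pi$ of degree less than $2J$ such that
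\begin{equation}\label{poly}
\sum_{i\le2K}\ell^i\sup_Q|\nabla^i(f-\pi)|\lesssim\ell^{-d/2}R^{-a}\La^{-2J}\|\delta^{J+a}\nabla^{2J}f\|_{L^2(Q)}.
\end{equation}
Apply this to $\varsigma$ and to $w$, with the two respective values of $a$. By \eqref{reg} with $j=J$, the functions $f-\pi$ satisfy \eqref{cells}.

A polynomial is controlled on $Q$ by its values on any subset of $Q'$ of half the measure. Let $\mathcal D_Q$ be the contribution of $Q'$ to $\mathcal D$. Since $r^h+r^{h+1}\approx R+|\varsigma|$ on $Q'$, on half of $Q'$ we have
\[
(R+|\varsigma|)^{\sigma-1}\varsigma^2+R^\sigma|w|^2\lesssim\ell^{-d}\mathcal D_Q\lesssim\La^{2d-4k}\ll R^{\sigma+1}.
\]
This forces $|\varsigma|\le R$ there, and hence $R^{\sigma-1}\varsigma^2\lesssim\ell^{-d}\mathcal D_Q$. As $\sum\mathcal D_Q\lesssim\La^{-4k}$, we obtain \eqref{cells}. Keeping a single cell gives \eqref{pt}. On $\p\Omega'$ one of $r^h,r^{h+1}$ vanishes and the other equals $|\varsigma|$, which gives the claim about the boundaries.

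Finally, apply \eqref{poly} to $r$ and $v$ on cells of $\Omega^h_t$, and control $\nabla^{2K}\pi$ on $Q'$ by \eqref{reg} with $j=K$. This gives $\ell^{2K}|\nabla^{2K}r|\lesssim\La^{-2-\theta}$ and $\ell^{2K}|\nabla^{2K}v|\lesssim\La^{-1-\theta}$. Recall that $\ell\ge\La^{-2}$. Interpolation on each cell with $|v|+|\nabla r|\lesssim1$, or with $|\nabla v|\le\cB$, yields \eqref{back}.
\end{proof}

\subsection{A Strichartz estimate for the differences}
Let $\eta=C\La^{-2-\theta}$, with $C$ so large that $\{r>\eta/2\}\subset\Omega'$. Define
\[
\mathcal N_h(t)=\sup_{\{r>2\eta\}}\big(\La^2|w|+\La|\nabla\varsigma|\big).
\]

\begin{lemma}\label{diff}
We have $\|\mathcal N_h\|_{L^q(0,T)}\lesssim\La^{-\delta_0/2}$.
\end{lemma}
\begin{proof}
By \eqref{pt}, the region $r\ge\La^{-1}$ contributes $O(\La^{1/2-\theta})$, which is acceptable. For the rest, divide $[0,T]$ into $O(\La^{1/2})$ intervals $I$ with $\int_I\cB\le\La^{-1/2}$. In particular $|I|\le\La^{-1/2}$. Let $t_I$ be a point where $\cB$ is smallest on $I$.

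\emph{Step 1: coordinates.} Let $D_t$ be the material derivative of $v$. Subtracting the equations for the two solutions, we find $D_t\psi=-\varsigma-\frac12|w|^2$ and
\begin{equation}\label{psi}
D_t^2\psi-\kappa r\Delta\psi-\nabla r\cdot\nabla\psi=2w\cdot\nabla\varsigma+\kappa\varsigma\Div v^{h+1}+w\cdot(w\cdot\nabla)v^{h+1}.
\end{equation}
In a boundary chart where $\p_dr\approx1$, define $(z,y)=\Theta(t,x)$ by
\[
D_t\Theta=0,\qquad\Theta(t_I,x)=(x_1,\dots,x_{d-1},r(t_I,x)-\eta).
\]
For $t\in I$ we have $r=(y+\eta)(1+O(\La^{-1/2}))$. Thus $\{r>2\eta\}\subset\{y>0\}\subset\Omega'$. Differentiating the transport equation and using \eqref{back} and $\int_I(\cB+\La^{1-\theta})\lesssim1$, we get
\begin{equation}\label{Theta}
\ell^i|\nabla^{i+1}\Theta|\lesssim1,\qquad0\le i\le K.
\end{equation}

Cover $\{0<y\le2\La^{-1}\}$ by boundedly overlapping cubes $S$ of side comparable to $\La^{-1}$ that rest on $\{y=0\}$. Let $\Xi$ be a value of $\nabla\Theta(t_I)$ on $S$, with rows $\Xi^i$. On $I\times S$ we have $r\lesssim\La^{-1}$ and
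\begin{equation}\label{osc}
|\nabla\Theta-\Xi|+|\nabla r-\Xi^d|+r|\nabla^2\Theta|\lesssim\La^{-1/2}\cB(t_I)+\int_I\cB\lesssim\La^{-1/2}\cB(t).
\end{equation}
Indeed, at $t_I$ this follows from the definition of $\cB$. The change along the flow is controlled by \eqref{gradr} and by the equation $D_t\Theta=0$, differentiated once and twice.

\emph{Step 2: the local equation.} Write $\psi=U(t,\Theta)$ and $g^{ij}=\kappa\,\Xi^i\cdot\Xi^j$. Then $\p_tU=D_t\psi$. Use \eqref{psi}, \eqref{osc}, \eqref{pt} and $\eta\lesssim\La^{-1/2}R$, and then \eqref{Theta}. On $I\times S$ this gives
\begin{align*}
|(\p_t^2+\cL_g)U|&\lesssim\La^{-1/2}\cB\,\big(R|\nabla^2U|+|\nabla U|\big)+\cB|\varsigma|\\
&\lesssim\La^{1/2}\cB\,R^{1/2}\big(\ell|\nabla w|+|w|\big)+\cB|\varsigma|.
\end{align*}
Let $\|\cdot\|_*$ be the $\ell^2$ sum over $S$ of the norms in $L^2(S,y^{\sigma-1})$. We have $\int_{Q\cap\{y>0\}}y^{\sigma-1}\lesssim|Q|R^{\sigma-1}$. Hence \eqref{cells} implies
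\[
\|y^{1/2}\nabla U\|_*+\|\p_tU\|_*\lesssim\La^{-2k},\qquad\int_I\|(\p_t^2+\cL_g)U\|_*\,dt\lesssim\La^{-2k}.
\]
Let $c_S$ be the weighted mean of $U(t_I)$ on $S$. The weighted Poincar\'e inequality at $t_I$, followed by integration in time, gives $\|U-c_S\|_*\lesssim\La^{-1/2-2k}$ on $I$.

Put $V_S=\chi_S(U-c_S)$. Here $\chi_S$ are cutoffs at scale $\La^{-1}$, supported in $S$, such that the sets $\{\chi_S=1\}$ cover the strip up to $y=0$. The commutator with $\cL_g$ is bounded by $C\La(y|\nabla U|+|U-c_S|)$, whose $\|\cdot\|_*$ norm is $O(\La^{1/2-2k})$. Since $|I|\le\La^{-1/2}$, we conclude that
\begin{equation}\label{VS}
\sum_S\Big(\|(\cL_g^{1/2}V_S,\p_tV_S)(t_I)\|+\int_I\|(\p_t^2+\cL_g)V_S\|\,dt\Big)^2\lesssim\La^{-4k}.
\end{equation}

\emph{Step 3: dispersion.} Let $\lambda=\La^{1+\epsilon}$. Lemma \ref{const}, Duhamel's formula and \eqref{VS} give
\[
\Big\|\sup_S\big(\La^2\|\nabla\Pi_{\le\lambda}V_S\|_{L^\infty}+\La\|\nabla\Pi_{\le\lambda}\p_tV_S\|_{L^\infty}\big)\Big\|_{L^q(I)}\lesssim\La^{1-\theta-\frac1q+(d+\sigma+1)\epsilon}.
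\]
For the high frequencies, \eqref{cells}, \eqref{Theta} and the chain rule give $|\nabla^iV_S|+|\nabla^i\p_tV_S|\lesssim\ell^{-i}$ for $i\le K$. The operator $\cL_g^j$ is a combination of terms $y^i\nabla^{j+i}$ with $i\le j$. Hence $\|\cL_g^jV_S\|+\|\cL_g^j\p_tV_S\|\lesssim\La^{2j}$ for $2j\le K$. Since $K\gg1/\epsilon$, the second part of Lemma \ref{const} shows that $1-\Pi_{\le\lambda}$ contributes $O(\La^{-1})$.

Finally, $|w|\lesssim|\nabla U|$ and $|\nabla\varsigma|\lesssim|\nabla\p_tU|+|w||\nabla w|$, where $\La|w||\nabla w|\lesssim\La^{1-2\theta}$ by \eqref{pt}. Adding up the intervals costs a factor $\La^{1/(2q)}$. By \eqref{gain} we obtain
\[
\|\mathcal N_h\|_{L^q(0,T)}\lesssim\La^{-\delta_0+(d+\sigma+1)\epsilon}+\La^{1/2-\theta}\lesssim\La^{-\delta_0/2}.\qedhere
\]
\end{proof}

\subsection{The end of the proof of Theorem \ref{nonlinear}}
We must add up differences that are defined on slightly different domains. At each time, extend every $(r^h,v^h)$ to $\R^d$ by Stein's extension operator. The first bound in \eqref{back} then holds outside the domain as well, with $\ell=\La^{-2}$.

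Let $h<h'\le h_1$ and $x\in\Omega_t^{h'}$, and keep the notation associated with $h$. By Lemma \ref{fixed}, the boundaries of $\Omega_t^h$ and $\Omega_t^{h'}$ are within $O(\eta)$ of each other. We may thus take $R=r^{h'}(x)+\La^{-2}$. Since $\La^{-\epsilon}\ell\gg\eta$, the ball of radius $\La^{-\epsilon}\ell$ about $x$ contains a ball of comparable radius inside $\{r^h>2\eta\}\cap\Omega_t^h$. On the larger ball, \eqref{back} shows that $w$ and $\nabla\varsigma$ differ from their Taylor polynomials of degree $K-1$ by $O(\La^{-K\epsilon})$. These polynomials are controlled by their values on the smaller ball. Hence
\begin{equation}\label{taylor}
\ell^i\big(\La^2|\nabla^iw|+\La|\nabla^{i+1}\varsigma|\big)(x)\lesssim\La^{2\epsilon}\big(\mathcal N_h(t)+\La^{-1}\big),\qquad i=0,1,2.
\end{equation}
Recall that $\ell\ge\La^{-2}$ and $R=\La^2\ell^2$. We also have $\|\nabla\varsigma\|_{C^{1/2}}\lesssim\La\|\nabla\varsigma\|_{L^\infty}+\La^{-1}\|\nabla^2\varsigma\|_{L^\infty}$. So \eqref{taylor} controls the contribution of $(\varsigma,w)$ to every term of $\cB^{h'}$, and
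\[
\cB^{h'}(t)\lesssim C(h_0)+\sum_{h_0\le h<h'}2^{2\epsilon h}\big(\mathcal N_h(t)+2^{-h}\big).
\]
By Lemma \ref{diff}, $\|\cB^{h'}\|_{L^q(0,T)}\le C_1$, where $C_1$ is independent of $h'$, $h_1$ and $T$. This improves \eqref{boot} as soon as $C_1T^{1-1/q}\le\epsilon_0/2$. By continuity and the continuation criterion, all the solutions exist up to such a time $T$ and satisfy \eqref{boot}. They are bounded in $\bH^{2k}$ by \eqref{reg}.

By Lemma \ref{fixed}, the boundaries converge uniformly to the boundary of a domain $\Omega_t$. The argument for \eqref{taylor}, applied to the bounds \eqref{pt}, gives $\|\varsigma\|_{C^1(\Omega_t)}+\|w\|_{C^{1/2}(\Omega_t)}\lesssim\La^{2\epsilon-\theta}$. Therefore $(r^h,v^h)$ converges in $L^\infty_t(C^1\times C^{1/2})$ to a pair $(r,v)$ with the given data, and $r$ vanishes simply on $\p\Omega_t$. By \eqref{taylor} and Lemma \ref{diff}, $(\nabla r^h,\nabla v^h)$ also converges in $L^q_t(C^{1/2}\times L^\infty)$. We can thus pass to the limit in \eqref{euler}. Since $q>2$, the theorem follows. \qed

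\begin{thebibliography}{99}
\bibitem{Ai} A. Ai, \emph{Low regularity solutions for gravity water waves}, Water Waves 1 (2019), 145--215.
\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, \emph{Strichartz estimates and the Cauchy problem for the gravity water waves equations}, Mem. Amer. Math. Soc. 256 (2018).
\bibitem{A1} O.-N. Avadanei, \emph{Strichartz estimates and gallery waves for the irrotational compressible Euler equation in a vacuum setting}, arXiv:2504.17932.
\bibitem{A2} O.-N. Avadanei, \emph{Counterexamples to Strichartz estimates for general irrotational compressible Euler backgrounds and positive estimates for a spherical isotropic background solution}, arXiv:2611.19555.
\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999), 1337--1377.
\bibitem{BGX} H. Bahouri, P. G\'erard and C.-J. Xu, \emph{Espaces de Besov et estimations de Strichartz g\'en\'eralis\'ees sur le groupe de Heisenberg}, J. Anal. Math. 82 (2000), 93--118.
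\bibitem{BL} N. Burq and M. Latocca, \emph{Strichartz estimates for a class of Baouendi--Grushin operators}, arXiv:2411.19808.
\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. 206 (2012), 515--616.
\bibitem{GLNY} Z. Guo, J. Li, K. Nakanishi and L. Yan, \emph{On the boundary Strichartz estimates for wave and Schr\"odinger equations}, J. Differential Equations 265 (2018), 5656--5675.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 41 (2024), 405--495. Numbering as in arXiv:2007.05668.
\bibitem{JM} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. 68 (2015), 61--111.
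\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
\bibitem{MS} S. J. Montgomery-Smith, \emph{Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations}, Duke Math. J. 91 (1998), 393--408.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.
\bibitem{T} D. Tataru, \emph{Strichartz estimates for operators with nonsmooth coefficients and the nonlinear wave equation}, Amer. J. Math. 122 (2000), 349--376.
\end{thebibliography}
\end{document}
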